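\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bm}{\mathbf{m}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Divergence of Fourier series]
{Divergence of Fourier series on non-amenable groups and quantum automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


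\begin{abstract}
Let $\Gamma$ be a finitely generated non-amenable group equipped with a word length. We prove that for every $p \ne 2$ there are elements of the non-commutative $L^p$-space of $\Gamma$ whose Fourier series, summed over balls, diverge in norm. For free groups this settles the range $3/2 < p < 3$ left open by Bo\.zejko and Fendler, in which all radial Fourier series converge. The same conclusion holds for the trace-preserving quantum automorphism group of a C$^\ast$-algebra of finite dimension at least $8$. As an application, we show that the transference between Fourier and Schur multipliers fails, for every $1<p<\infty$ with $p \ne 2$, on every discrete group containing a non-abelian free subgroup.
\end{abstract}
\maketitle

\section{Introduction} \label{section:intro}

Take a function $f \in L^p(\T)$, where $1 < p < \infty$. A classical theorem of M. Riesz says that the partial sums of its Fourier series converge to $f$ in norm. In several variables the shape of the region of summation matters. Convergence persists for the balls of the standard word metric on $\Z^n$, which are polytopes, while Fefferman \cite{Fe} showed that it fails for Euclidean balls whenever $p \ne 2$.

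The question makes sense for any group $\Gamma$ with a finite symmetric generating set and associated word length $|\cdot|$. One replaces $L^p(\T)$ by the non-commutative $L^p$-space of the group von Neumann algebra $L\Gamma$, and asks whether the partial sum operators
\[Q_N : \sum_{g \in \Gamma} x_g \lambda(g) \longmapsto \sum_{|g| \le N} x_g\lambda(g) \qquad (N \in \N)\]
are uniformly bounded on $L^p(L\Gamma)$. For the free groups $\F_r$, Bo\.zejko and Fendler \cite{BoFe06} studied this problem on radial elements, where it becomes a problem about orthogonal polynomials. They found that the radial expansions fail to converge in general for $p < 3/2$ and for $p > 3$, but do converge for $3/2 < p < 3$. This left open whether \emph{all} Fourier series on $\F_r$ converge in the latter range. Other sharp truncations are now well understood: Mei and Ricard \cite{MeRi} proved that the projection onto the words with a given first letter is bounded on $L^p(L\F_r)$ for all $1<p<\infty$, and Parcet, de la Salle and Tablate \cite{PaSaTa} obtained a local version of Fefferman's theorem for smooth domains in Lie groups. These results do not apply to word balls, and as far as we know the problem has remained open for every $p \ne 2$ in $(3/2,3)$.

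The purpose of this paper is to solve it. We show that $\|Q_N\|_{L^p \to L^p} \to \infty$ for every $p \ne 2$, and that this happens for \emph{every} finitely generated non-amenable group and every word length (Theorem \ref{thm:groups}). On $\F_r$ with $r \ge 3$, the norms grow at least like $N^{\frac12|\frac12 - \frac1p|}$ (Theorem \ref{thm:free}). We also prove divergence for the trace-preserving quantum automorphism group of a finite dimensional C$^\ast$-algebra $B$ with $\dim B \ge 8$ (Theorem \ref{thm:quantum}). This covers the quantum permutation groups $S_n^+$, $n \ge 8$.

In Brannan's study \cite{Br} of these quantum groups, multipliers which are functions of the length are handled through the commutative algebra of characters. The characters are Chebyshev polynomials, and their growth at the edge of the spectrum is what makes the rapid decay inequality sharp. (For free groups, the corresponding facts go back to Haagerup \cite{Ha}; see also \cite{FiPi}.) We use similar algebras to build test elements. A wave packet of Chebyshev polynomials becomes unusually concentrated when its frequency approaches the edge. One edge produces only the thresholds $3/2$ and $3$ of \cite{BoFe06}. The new step is to multiply many \emph{freely independent} wave packets with staggered frequencies, so that the product is concentrated for a whole interval of frequencies (Theorem \ref{thm:core}). We then carry this example to other groups by means of Gaussian random elements. That step is the usual derivation of asymptotic freeness from the vanishing of crossing pairings, as in \cite{Vo, BaBoHa}. For groups we control the crossings by a commuting probability argument in the spirit of Tointon \cite{To}. For quantum groups we use an ingredient of \cite{Br}, the spectral gap of the ``conjugation by generators'' map, which was adapted there from Vaes and Vergnioux \cite{VaVe}.

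Our results also bear on the relation between Fourier and Schur multipliers. A bounded function $\varphi$ on $\Gamma$ defines a Fourier multiplier on $L^p(L\Gamma)$ and a Schur multiplier $[\varphi(s^{-1}t)]$ on the Schatten class $\mc S^p(\ell^2\Gamma)$. Their completely bounded norms agree when $p = \infty$ \cite{BoFe84}, and for all $p$ when $\Gamma$ is amenable, by Neuwirth and Ricard \cite{NeRi}. Whether amenability is needed was left open in \cite{NeRi} and by Caspers and de la Salle \cite{CaSa}, who found an obstruction to extending the known proof. We show that any group containing $\F_2$ has a subset whose indicator function is a completely bounded Schur multiplier for all $1<p<\infty$, but is a bounded Fourier multiplier only for $p=2$ (Theorem \ref{thm:transference}).

The paper is arranged as follows. Section \ref{section:prelims} collects notation and background. The test elements are built in Section \ref{section:radial}, and the divergence theorems are deduced in Section \ref{section:divergence}. Section \ref{section:schur} treats Schur multipliers. Section \ref{section:appendix} is an appendix with the proof of Lemma \ref{lem:packets}, an elementary estimate on wave packets.

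\section{Preliminaries} \label{section:prelims}

\subsection{Notation}
Throughout, $(\mc M,\tau)$ is a von Neumann algebra with a faithful normal tracial state, $\|x\|_p = \tau(|x|^p)^{1/p}$ and $\langle x|y \rangle = \tau(x^*y)$. We refer to \cite{PiXu03} for H\"older's inequality, duality and complex interpolation for the spaces $L^p(\mc M)$. The conjugate exponent of $p$ is $p'$, and $\|T\|_{p \to p} \in [0,\infty]$ is the norm of a map $T$ on $L^p(\mc M)$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. The set $\N$ contains $0$.

\subsection{Length Decompositions}

\begin{defn}
A \emph{length decomposition} of $(\mc M,\tau)$ is an orthogonal decomposition $L^2(\mc M) = \bigoplus_{k \in \N} L^2_k$ into finite dimensional subspaces of $\mc M$, with $L^2_0 = \C1$. We write $P_k$ for the orthogonal projection onto $L^2_k$, and $Q_N = \sum_{k \le N}P_k$.
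\end{defn}

Each $Q_N$ is bounded on each $L^p(\mc M)$. If $\|Q_N\|_{p \to p} \to \infty$, the uniform boundedness principle gives an $x \in L^p(\mc M)$ whose partial sums $Q_Nx$ are unbounded.

\begin{rem} \label{rem:reduction}
Let $T$ be an orthogonal projection on $L^2(\mc M)$. By duality, $\|T\|_{p \to p} = \|T\|_{p' \to p'}$. By interpolation between $L^2$ and $L^p$,
\[\|T\|_{p \to p} \ge \|T\|_{4 \to 4}^{4(\frac12 - \frac1p)} \qquad (4 \le p \le \infty).\]
It will therefore suffice to prove all of our lower bounds for $2 < p \le 4$.
\end{rem}

\begin{ex} \label{ex:group}
Let $\Gamma$ be a finitely generated group with a word length and let $\mc M = L\Gamma$. Then $L^2_k = \mathrm{span}\{\lambda(g) : |g| = k\}$ is a length decomposition.
\end{ex}

\begin{ex} \label{ex:quantum}
Let $B$ be a finite dimensional C$^\ast$-algebra with $\dim B \ge 5$, and let $\G$ be the quantum automorphism group of $B$ with its canonical trace. The following facts are recalled in \cite[Sections 2 and 3]{Br}. The Haar state $\tau$ on $\mc M = L^\infty(\G)$ is a trace. The irreducible unitary representations $U^k = [u^k_{ij}]$ are indexed by $k \in \N$, are self-conjugate, and satisfy
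\begin{align} \label{eqn:fusion}
U^0 = 1, \qquad U^1 \boxtimes U^k \cong U^{k-1} \oplus U^k \oplus U^{k+1} \qquad (k \ge 1).
\end{align}
Their dimensions are $d_k = (q^{-2k-1} - q^{2k+1})/(q^{-1}-q)$, where $0<q<1$ and $q + q^{-1} = \sqrt{\dim B}$. The spaces $L^2_k = \mathrm{span}\{u^k_{ij}\}$ are closed under adjoints and form a length decomposition, and $\{d_k^{1/2}u_{ij}^k\}$ is an orthonormal basis of $L^2_k$.
\end{ex}

\subsection{Products of Free Elements}
We refer to \cite{NiSp} for free independence. We need only the following consequences of it.

\begin{lem} \label{lem:free}
Let $x_1, \ldots, x_r$ belong, respectively, to freely independent von Neumann subalgebras $A_1, \ldots, A_r$ of $\mc M$, and let $x = x_1 \cdots x_r$. Then $\|x\|_2 = \prod_i \|x_i\|_2$, and
\[\|x\|_4^4 \le \sum_{j} \|x_j\|_4^4\prod_{i \ne j}\|x_i\|_2^4, \qquad \|x\|_1 \le \min_j \ \|x_j\|_1\prod_{i \ne j}\|x_i\|_2.\]
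\end{lem}

\begin{proof}
Let $u,v$ lie in free subalgebras, and put $a = u^*u$ and $b = vv^*$. Then $\|uv\|_2^2 = \tau(ab) = \tau(a)\tau(b)$ and
\[\|uv\|_4^4 = \tau(abab) = \tau(a^2)\tau(b)^2 + \tau(a)^2\tau(b^2) - \tau(a)^2\tau(b)^2.\]
The first two assertions follow by induction. For the third, use the polar decomposition to write $x_j = uv$ with $u,v \in A_j$ and $\|u\|_2 = \|v\|_2 = \|x_j\|_1^{1/2}$. Then $\|x\|_1 \le \|x_1 \cdots x_{j-1}u\|_2\|vx_{j+1}\cdots x_r\|_2$, and the first assertion applies to both factors.
\end{proof}

\section{Radial Algebras and Their Free Products} \label{section:radial}

\subsection{Two Radial Algebras}
We work with a commutative algebra $A = L^\infty([0,\pi],\mu)$ and an orthonormal sequence $\{e_m\}_{m \ge 1} \subset A$ of mean zero polynomials in $\cos t$. There are two cases of interest.

\begin{ex} \label{ex:semicircular}
Let $A$ be generated by a standard semicircular element $s = 2\cos t$, and let $S_m$ be the monic Chebyshev polynomials of the second kind. Then
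\[d\mu = \frac{2}{\pi}\sin^2t \, dt, \qquad e_m = S_m(s) = \frac{\sin(m+1)t}{\sin t}.\]
\end{ex}

\begin{ex} \label{ex:radial}
Let $\chi_m = \sum_{|g| = m}\lambda(g) \in L\F_2$, let $A$ be generated by $\chi_1 = 2\sqrt3\cos t$, and put $e_m = \chi_m/\|\chi_m\|_2$. Kesten's formula for the law of $\chi_1$ and the relations $\chi_1^2 = \chi_2 + 4$ and $\chi_1\chi_m = \chi_{m+1} + 3\chi_{m-1}$ ($m \ge 2$) give
\[d\mu = \frac{6}{\pi}\,\frac{\sin^2t}{1+3\sin^2t}\, dt, \qquad e_m = \frac{\sqrt3}{2}\,\frac{\sin(m+1)t - \frac13\sin(m-1)t}{\sin t}.\]
See \cite{FiPi}.
\end{ex}

In both cases there is a smooth function $\zeta$ with $|\zeta| \le 1$ and $|\zeta'| \le 1$ such that
\begin{align} \label{eqn:radial}
e_m(t)\sin t = \zeta(t)e^{imt} + \overline{\zeta(t)}e^{-imt} \quad (m \ge 1), \qquad \text{and} \qquad d\mu \le 2\sin^2t\,dt.
\end{align}
Indeed, take $\zeta(t) = \frac{1}{2i}e^{it}$ in the first case and $\zeta(t) = \frac{\sqrt3}{4i}(e^{it} - \frac13e^{-it})$ in the second. For the rest of this section, $A$ is either of these algebras.

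\begin{notat} \label{notat:products}
Fix $n \ge 1$, and let $A^{(0)}, \ldots, A^{(n+1)}$ be freely independent copies of $A$ in $(\mc M,\tau)$. For a tuple $\bm = (m_0, \ldots, m_{n+1})$ of positive integers, put
\[e_\bm = e^{(0)}_{m_0}e^{(1)}_{m_1}\cdots e^{(n+1)}_{m_{n+1}}, \qquad |\bm| = m_0 + \cdots + m_{n+1}.\]
By freeness the $e_\bm$ are orthonormal. For a finite sum $x = \sum_\bm x_\bm e_\bm$ we write $x^{[k]} = \sum_{|\bm| = k}x_\bm e_\bm$ and $x^{[\le k]} = \sum_{|\bm| \le k}x_\bm e_\bm$.
\end{notat}

All of our divergence results rest on the following theorem.

\begin{thm} \label{thm:core}
For each $n \ge 1$ there are a non-zero $x \in \mathrm{span}\{e_\bm : |\bm| \le 9n^2\}$ and an integer $1 \le l \le 9n^2$ such that
\[\|x^{[l]}\|_p \ge c\,n^{\frac12 - \frac1p}\|x\|_p \qquad (2 \le p \le 4).\]
\end{thm}

\subsection{Wave Packets}
For $M \ge 1$ let $D_M(t) = \sum_{m=1}^Me^{imt}$, and normalize its cube in $L^2(\T, \frac{dt}{2\pi})$:
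\[f_M(t) = \frac{D_M(t)^3}{\|D_M^3\|_2} = \sum_{m=3}^{3M}a_{M,m}e^{imt}.\]
The \emph{wave packet} of length $M$ and frequency $\theta \in \R$ is
\[g_{M,\theta} = \sum_{m=3}^{3M}a_{M,m}e^{im\theta}e_m \in A.\]
Clearly $\|g_{M,\theta}\|_2 = 1$. The next lemma says that the $L^1$-norm of a wave packet drops when $\theta$ is near $0$, and that away from $0$ and $\pi$ it behaves like a translate of $f_M$.

\begin{lem} \label{lem:packets}
For every $M \ge 1$, the following hold.
\begin{enumerate}
\item \label{edge} $\|g_{M,\theta}\|_1 \le CM^{-1/2}(|\theta| + M^{-1})$ for $|\theta| \le \pi$.
\item \label{bulk} $\|g_{M,\theta}\|_\infty \le CM^{1/2}$ for $\pi/4 \le \theta \le 3\pi/4$.
\item \label{overlap} $\big\|\int_{\pi/4}^{3\pi/4}|g_{M,\theta}|\,d\theta\big\|_\infty \le CM^{-1/2}$.
\end{enumerate}
\end{lem}

The proof is a direct calculation from \eqref{eqn:radial}, and is given in Section \ref{section:appendix}.

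\subsection{The Test Elements}
Put $\theta_j = \frac{\pi j}{4n}$ for $1 \le j \le n$, and consider the product
\[z_\theta = g^{(0)}_{n^2,\theta}\ g^{(1)}_{n,\theta - \theta_1}\,g^{(2)}_{n,\theta - \theta_2}\cdots g^{(n)}_{n,\theta - \theta_n}\ g^{(n+1)}_{n^2,\theta}.\]
Write $z = z_0$. Expanding the product gives
\[z_\theta = \sum_{k=1}^{9n^2}e^{ik\theta}z^{[k]}, \qquad \sum_{k=1}^{9n^2}\|z^{[k]}\|_2^2 = 1.\]
Choose $l$ so that $\sigma := \|z^{[l]}\|_2$ is maximal. Then $\sigma \ge \frac{1}{3n}$. Let $I = [0,\pi/4]$ and $J = [\pi/2,3\pi/4]$, and define
\[w = \int_I e^{-il\theta}z_\theta\,\frac{d\theta}{2\pi}, \qquad x = \int_J e^{-il\theta}z_\theta\,\frac{d\theta}{2\pi}.\]
Both intervals have length $\pi/4$, so
\begin{align} \label{eqn:same}
w^{[l]} = x^{[l]} = \tfrac18z^{[l]}.
\end{align}
For $\theta \in I$, one of the middle factors of $z_\theta$ has frequency close to $0$. This makes $w$ concentrated.

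\begin{lem} \label{lem:w}
We have $\|w\|_{p'} \le C\sigma n^{-(\frac12 - \frac1p)}$ for $2 \le p \le 4$.
\end{lem}

\begin{proof}
We have $w = \sum_k b_kz^{[k]}$, where the $b_k$ are distinct Fourier coefficients of the indicator function of $I$. By Bessel's inequality and the choice of $l$, $\|w\|_2 \le \sigma$.

For $\theta \in I$, pick $j$ with $|\theta - \theta_j| \le \frac{\pi}{4n}$. Lemmas \ref{lem:free} and \ref{lem:packets}\eqref{edge} give $\|z_\theta\|_1 \le \|g_{n,\theta-\theta_j}\|_1 \le Cn^{-3/2}$. Hence $\|w\|_1 \le Cn^{-3/2} \le 3C\sigma n^{-1/2}$. Now apply H\"older's inequality $\|w\|_{p'} \le \|w\|_1^{1-2/p}\|w\|_2^{2/p}$.
\end{proof}

For $\theta \in J$, every factor of $z_\theta$ has its frequency in $[\pi/4,3\pi/4]$. In this range the two outer factors keep the different $z_\theta$ apart, and $x$ is not concentrated at all.

\begin{lem} \label{lem:x}
We have $\|x\|_4 \le C\sigma$.
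\end{lem}

\begin{proof}
For $\theta \in J$, factor $g_{n^2,\theta} = u_\theta v_\theta$ in $A$, where $u_\theta = |v_\theta| = |g_{n^2,\theta}|^{1/2}$. By Lemma \ref{lem:packets},
\begin{align} \label{eqn:uv}
\|u_\theta\|_\infty^2 \le Cn, \qquad \Big\|\int_Ju_\theta^2\,d\theta\Big\|_\infty \le \frac Cn, \qquad \|v_\theta\|_2^2 \le \frac Cn, \qquad \|v_\theta\|_4^4 = 1.
\end{align}
Consider the linear map
\[\Lambda : L^r\big(J,\tfrac{d\theta}{2\pi};L^r(\mc M)\big) \to L^r(\mc M), \qquad \Lambda(Z) = \int_Ju_\theta^{(0)}Z_\theta\, u_\theta^{(n+1)}\,\frac{d\theta}{2\pi},\]
whose domain is the $L^r$-space of $L^\infty(J)\overline{\otimes}\mc M$. For $r=1$ its norm is at most $Cn$, by the first bound in \eqref{eqn:uv}. For $r = \infty$ its norm is at most $C/n$, by the second bound and the Cauchy--Schwarz inequality. By interpolation, its norm for $r=4$ is at most $Cn^{1/4}n^{-3/4} = Cn^{-1/2}$.

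Now $x = \Lambda(Z)$, where $Z_\theta = e^{-il\theta}v_\theta^{(0)}g^{(1)}_{n,\theta-\theta_1}\cdots g^{(n)}_{n,\theta-\theta_n}v_\theta^{(n+1)}$. By Lemma \ref{lem:packets}\eqref{bulk}, each middle factor $g$ satisfies $\|g\|_4^4 \le \|g\|_\infty^2\|g\|_2^2 \le Cn$. Lemma \ref{lem:free} and \eqref{eqn:uv} then yield
\[\|Z_\theta\|_4^4 \le 2\|v_\theta\|_4^4\|v_\theta\|_2^4 + n\cdot Cn\cdot\|v_\theta\|_2^8 \le Cn^{-2}.\]
Therefore $\|x\|_4 \le Cn^{-1/2}n^{-1/2} \le 3C\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
By \eqref{eqn:same}, $\langle w|x^{[l]}\rangle = \sigma^2/64$. Lemma \ref{lem:w} thus gives $\|x^{[l]}\|_p \ge c\sigma n^{\frac12 - \frac1p}$, while Lemma \ref{lem:x} gives $\|x\|_p \le \|x\|_4 \le C\sigma$.
\end{proof}

\section{Divergence of Partial Sums} \label{section:divergence}

\subsection{Free Groups} \label{section:free}
In a free group of rank at least three, the elements of Section \ref{section:radial} can be realized exactly, and we obtain a rate of divergence.

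\begin{thm} \label{thm:free}
Let $3 \le r < \infty$ and give $\F_r$ its standard word length. Then for all $N \ge 1$ and $1 \le p \le \infty$,
\[\min\big\{\|P_N\|_{p \to p}, \|Q_N\|_{p \to p}\big\} \ge c\,N^{\frac12|\frac12 - \frac1p|}.\]
\end{thm}

\begin{rem}
The property of rapid decay \cite{Ha} gives $\|P_N\|_{\infty \to \infty} \le N+1$, and hence $\|P_N\|_{p \to p} \le (N+1)^{2|\frac12 - \frac1p|}$. So the growth is polynomial for every $p \ne 2$. We do not determine the exact exponent.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We may assume that $2 < p \le 4$ (Remark \ref{rem:reduction}) and that $N \ge 11$. Let $n$ be the largest integer with $11n^2 \le N$. Let $a_1,a_2,b$ be three of the free generators, and let $A \subset L\langle a_1,a_2\rangle$ be the algebra of Example \ref{ex:radial}. The subgroups $b^j\langle a_1,a_2\rangle b^{-j}$ generate their free product, so we may take $A^{(j)} = \lambda(b^j)A\lambda(b^{-j})$ in Notation \ref{notat:products}.

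For $k \in \N$, the map $\iota_k(y) = y\lambda(b^{n+1+k})$ is isometric on $L^p$, and
\[\iota_k(e_\bm) = e_{m_0}\lambda(b)e_{m_1}\lambda(b)\cdots\lambda(b)e_{m_{n+1}}\lambda(b^k)\]
is supported on words of length exactly $|\bm| + n+1+k$. Take $x$ and $l$ from Theorem \ref{thm:core}, and put $k = N - l - n - 1 \ge 0$. Then
\begin{align} \label{eqn:shift}
P_N\iota_k(x) = \iota_k(x^{[l]}), \qquad Q_N\iota_k(x) = \iota_k(x^{[\le l]}), \qquad Q_N\iota_{k+1}(x) = \iota_{k+1}(x^{[\le l-1]}).
\end{align}
Since $x^{[l]} = x^{[\le l]} - x^{[\le l-1]}$, both $\|P_N\|_{p \to p}$ and $2\|Q_N\|_{p\to p}$ are at least $cn^{\frac12 - \frac1p}$.
\end{proof}

\subsection{A Gaussian Transfer Principle} \label{section:transfer}
In general we can only realize the elements of Section \ref{section:radial} approximately. We now isolate two conditions under which this is enough.

\begin{notat}
Suppose that for each $K \ge 1$ we are given a finite family $\{y_a\}_{a \in \mc I_K}$ of self-adjoint elements of $\mc M$ with $\sum_ay_a^2 = 1$. For $\alpha = (a_1,\ldots,a_r) \in \mc I_K^r$ we write $y_\alpha = y_{a_1}\cdots y_{a_r}$. Note that $\sum_{\alpha}\|y_\alpha\|_2^2 = 1$. For a pairing $\pi$ of $\{1,\ldots,r\}$, put
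\[\tau_K(\pi) = \sum_{\alpha}\tau(y_\alpha),\]
where $\alpha$ runs over the elements of $\mc I_K^r$ which are constant on each block of $\pi$. Deleting a block $\{i,i+1\}$ does not change $\tau_K(\pi)$. In particular, $\tau_K(\pi) = 1$ if $\pi$ is non-crossing.
\end{notat}

\begin{prop} \label{prop:transfer}
Let $(\mc M,\tau)$ have a length decomposition, and let $\{y_a\}_{a \in \mc I_K}$ be as above. Assume the following.
\begin{enumerate}
\item \label{crossing} $\lim_{K\to\infty}\tau_K(\pi) = 0$ for every pairing $\pi$ which has a crossing.
\item \label{speed} There is a $\kappa > 0$ such that for all $r \ge 1$ and $\epsilon > 0$,
\[\lim_{K \to \infty}\ \sum_{k:\,|k/K - \kappa r| > \epsilon}\ \sum_{\alpha \in \mc I_K^r}\|P_ky_\alpha\|_2^2 = 0.\]
\end{enumerate}
Then $\lim_{N\to\infty}\|Q_N\|_{p \to p} = \infty$ for every $p \in [1,\infty]\setminus\{2\}$.
\end{prop}

\begin{proof}
We may assume that $2 < p \le 4$. Fix $n$, and let $s = (s_0,\ldots,s_{n+1})$ be a free family of standard semicircular elements. As in Example \ref{ex:semicircular}, we regard $e_\bm = S_{m_0}(s_0)\cdots S_{m_{n+1}}(s_{n+1})$ as a non-commutative polynomial in $s$.

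Let $\gamma_{j,a}$ be independent standard real Gaussian variables on a probability space $\Omega$, and define $s^K = (s^K_0,\ldots,s^K_{n+1})$ by
\[s_j^K = \sum_{a \in \mc I_K}\gamma_{j,a}y_a.\]
We compute norms and inner products of $\mc M$-valued random variables using the trace $\E\otimes\tau$. Acting pointwise, $Q_N$ has the same norm on $L^p(\Omega;L^p(\mc M))$ as on $L^p(\mc M)$.

By Wick's formula, $(\E\otimes\tau)(s^K_{j_1}\cdots s^K_{j_r})$ is the sum of $\tau_K(\pi)$ over the pairings $\pi$ on whose blocks $(j_1,\ldots,j_r)$ is constant. By \eqref{crossing}, the moments of $s^K$ therefore converge to those of $s$. So for any polynomial $f$, the law of $|f(s^K)|^2$ converges in moments to the compactly supported law of $|f(s)|^2$. This gives weak convergence with bounded moments of all orders, and hence
\begin{align} \label{eqn:norms}
\lim_{K\to\infty}\|f(s^K)\|_t = \|f(s)\|_t \qquad (1 \le t < \infty).
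\end{align}

Fix $d \in \N$, and let $K = K(N)$ be the integer part of $N/(\kappa(d+\frac12))$. We claim that for each $\bm$, as $N \to \infty$,
\begin{align} \label{eqn:claim}
\|(1-Q_N)e_\bm(s^K)\|_2 \to 0 \ \text{ if } |\bm| \le d, \qquad \|Q_Ne_\bm(s^K)\|_2 \to 0 \ \text{ if } |\bm| > d.
\end{align}
Put $r = |\bm|$. The polynomial $e_\bm$ is a monomial $s_{j_1}\cdots s_{j_r}$ plus terms of lower degree. The orthogonal projection of $e_\bm(s^K)$ onto the $r$th Wiener chaos is thus
\[W_K = \sum_{\alpha = (a_1,\ldots,a_r)}{:}\gamma_{j_1,a_1}\cdots\gamma_{j_r,a_r}{:}\ y_\alpha,\]
where the colons denote Wick products. Let $H$ be the group of permutations of $\{1,\ldots,r\}$ which fix the tuple $(j_1,\ldots,j_r)$. For any orthogonal projection $Q$ on $L^2(\mc M)$, the formula for the covariance of Wick products \cite[Chapter 3]{Ja} and the Cauchy--Schwarz inequality give
\begin{align} \label{eqn:chaos}
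\|QW_K\|_2^2 = \sum_{\rho \in H}\sum_{\alpha \in \mc I_K^r}\langle Qy_{\alpha\circ\rho}|Qy_\alpha\rangle \le r!\sum_{\alpha \in \mc I_K^r}\|Qy_\alpha\|_2^2.
\end{align}
First take $Q = 1$. Each inner sum in the middle expression is then $\tau_K(\pi)$ for a pairing $\pi$ of $2r$ points, and $\pi$ is non-crossing exactly when $\rho$ is the identity. Hence $\|W_K\|_2 \to 1$. Also $\|e_\bm(s^K)\|_2 \to 1$ by \eqref{eqn:norms}, so $\|e_\bm(s^K) - W_K\|_2 \to 0$ by orthogonality. Next take $Q = 1-Q_N$ if $r \le d$, and $Q = Q_N$ if $r > d$. Since $N/K \to \kappa(d+\frac12)$, the right side of \eqref{eqn:chaos} tends to $0$ by \eqref{speed}. This proves \eqref{eqn:claim}.

Let $L = \liminf_N\|Q_N\|_{p\to p}$, and take $x$ and $l$ from Theorem \ref{thm:core}. For every polynomial $f$, \eqref{eqn:norms} and \eqref{eqn:claim} give
\[|\langle f(s)|x^{[\le d]}\rangle| = \lim_{N\to\infty}|\langle f(s^K)|Q_Nx(s^K)\rangle| \le L\,\|f(s)\|_{p'}\|x\|_p.\]
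Polynomials in $s$ are dense in the $L^{p'}$-space of the algebra they generate, so $\|x^{[\le d]}\|_p \le L\|x\|_p$. Using this for $d = l$ and $d = l-1$, we find that $2L \ge cn^{\frac12 - \frac1p}$. As $n$ was arbitrary, $L = \infty$.
\end{proof}

\subsection{Non-amenable Groups}
We can now prove our main result. It applies in particular to $\F_2$, and to $\F_r$ with any finite generating set.

\begin{thm} \label{thm:groups}
Let $\Gamma$ be a non-amenable group, equipped with the word length of a finite symmetric generating set $\Sigma$. Then $\lim_{N\to\infty}\|Q_N\|_{p\to p} = \infty$ for every $p \in [1,\infty]\setminus\{2\}$.
\end{thm}

Let $\nu = \frac12\delta_e + \frac{1}{2|\Sigma|}\sum_{u \in \Sigma}\delta_u$, and let $\nu_K$ be its $K$th convolution power. The following lemma is well known (see \cite{To} for a more precise statement), and we include its short proof.

\begin{lem} \label{lem:cosets}
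There are numbers $\epsilon_K \to 0$ such that $\nu_K(gH) \le \epsilon_K$ for all $g \in \Gamma$ and all subgroups $H \le \Gamma$ of infinite index.
\end{lem}

\begin{proof}
Let $T$ be the Markov operator of $\nu$ on $\ell^2(\Gamma/H)$, and let $f = T^K\delta_H$, so that $f(gH) = \nu_K(gH)$. Since $0 \le T \le 1$,
\[\frac{1}{4|\Sigma|}\sum_{u\in\Sigma}\|u\cdot f - f\|_2^2 = \langle f|(1-T)f\rangle \le \max_{0\le t\le1}t^{2K}(1-t) \le \frac{1}{2K}.\]
So $f$ changes by at most $(2|\Sigma|/K)^{1/2}$ along each edge of the Schreier graph. This graph is infinite and connected, so every ball of radius $R$ has at least $R$ vertices. As $f$ has total mass $1$, one of these vertices has $f \le 1/R$. Thus $f \le 1/R + R(2|\Sigma|/K)^{1/2}$ everywhere. Take $R = \lceil K^{1/4}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
We apply Proposition \ref{prop:transfer} to the family consisting of $\nu_K(g)^{1/2}\,\mathrm{Re}\,\lambda(g)$ and $\nu_K(g)^{1/2}\,\mathrm{Im}\,\lambda(g)$, for $g$ in the support of $\nu_K$. Since $\nu_K$ is symmetric,
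\begin{align} \label{eqn:covgroup}
\sum_ay_a\otimes y_a = \sum_g\nu_K(g)\,\lambda(g)\otimes\lambda(g)^*.
\end{align}
In particular, $\sum_a y_a^2 = 1$.

By \eqref{eqn:covgroup}, $\sum_{\alpha\in\mc I_K^r}\|P_ky_\alpha\|_2^2$ is the probability that the $\nu$-random walk $(X_m)$ satisfies $|X_{Kr}| = k$. Kingman's subadditive ergodic theorem shows that $|X_m|/m$ converges almost surely to a constant $\kappa$. By Kesten's criterion, $\sup_g\nu_m(g) \le \|\lambda(\nu)\|^m$ decays exponentially (see \cite{Wo} for both facts). Balls grow at most exponentially, so $\kappa > 0$. This is condition \eqref{speed}.

Again by \eqref{eqn:covgroup}, $\tau_K(\pi)$ is the probability that a certain random word equals $e$. The word is formed by choosing an independent element of law $\nu_K$ for each block of $\pi$, and placing it at the first point of the block and its inverse at the second. Suppose that two blocks cross, and call their elements $g$ and $h$. After conditioning on the other blocks and permuting cyclically, the event becomes
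\[g\,(k_1hk_2)\,g^{-1}\,k_3h^{-1}k_4 = e\]
for fixed $k_1,\ldots,k_4 \in \Gamma$. Let $\Delta$ be the normal subgroup of elements with finite conjugacy class. Each finitely generated subgroup of $\Delta$ has a center of finite index, so $\Delta$ is amenable and has infinite index in $\Gamma$. By Lemma \ref{lem:cosets}, $k_1hk_2 \in \Delta$ with probability at most $\epsilon_K$. For every other value of $h$, the equation confines $g$ to at most one left coset of the centralizer of $k_1hk_2$, which has infinite index. Hence $0 \le \tau_K(\pi) \le 2\epsilon_K$, and condition \eqref{crossing} holds.
\end{proof}

\subsection{Quantum Automorphism Groups}
We now return to the setting of Example \ref{ex:quantum}.

\begin{thm} \label{thm:quantum}
Let $\G$ be the quantum automorphism group of a finite dimensional C$^\ast$-algebra $B$ with its canonical trace. If $\dim B \ge 8$, then $\lim_{N\to\infty}\|Q_N\|_{p\to p} = \infty$ on $L^p(\G)$ for every $p \in [1,\infty]\setminus\{2\}$.
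\end{thm}

Centralizers are not available here. In their place we use the unital, completely positive, trace-preserving map
\[\Phi(y) = \frac{1}{d_1}\sum_{i,j}u^1_{ij}\,y\,(u^1_{ij})^* = \frac{1}{d_1}\sum_{i,j}(u^1_{ij})^*\,y\,u^1_{ij}.\]
The two sums agree because the tensor $\sum_v v\otimes v^*$ is the same for all orthonormal bases $\{v\}$ of $L^2_1$. In particular, $\Phi$ is a self-adjoint contraction on $L^2(\G)$. Brannan writes $1-\Phi$ as a multiple of $T^*T$ for a commutator operator $T$, and bounds $T$ from below. This gives the following result.

\begin{thm}[{\cite[Section 5]{Br}}] \label{thm:gap}
If $\dim B \ge 8$, there is an $\epsilon_0 > 0$ such that $\langle y|\Phi(y)\rangle \le (1-\epsilon_0)\|y\|_2^2$ whenever $\tau(y) = 0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
In the algebraic tensor product of $L^\infty(\G)$ with its opposite algebra, put
\[R_k = \frac{1}{d_k}\sum_{i,j}u^k_{ij}\otimes(u^k_{ij})^*.\]
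The assignment $[u_{ij}] \mapsto \sum u_{ij}\otimes u_{ij}^*$ depends only on the unitary equivalence class of a representation. It is additive on direct sums and multiplicative on tensor products. So \eqref{eqn:fusion} gives
\[R_1R_k = \frac{d_{k-1}R_{k-1} + d_kR_k + d_{k+1}R_{k+1}}{d_1d_k} \qquad (k \ge 1).\]
Consequently $\big(\frac{R_0+R_1}{2}\big)^K = \sum_k\nu_K(k)R_k$, where $\nu_K$ now denotes the law at time $K$ of a nearest neighbor Markov chain $(X_m)$ on $\N$ started at $0$. The mean increment of this chain is $\frac12$ at $0$, and is $\frac{d_{k+1}-d_{k-1}}{2d_1d_k}$ at $k \ge 1$. These numbers are positive and converge to $\kappa = \frac{q^{-2}-q^2}{2d_1} > 0$. The strong law for martingales with bounded increments shows first that $X_m \to \infty$, and then that $X_m/m \to \kappa$, almost surely.

Choose an orthonormal basis of self-adjoint elements in each $L^2_k$. Let $\{y_a\}_{a \in \mc I_K}$ consist of the elements $\nu_K(k)^{1/2}d_k^{-1}v$, where $k \le K$ and $v$ runs over the basis of $L^2_k$. Then $\sum_ay_a\otimes y_a = \big(\frac{R_0+R_1}{2}\big)^K$. It follows that $\sum_a y_a^2 = 1$ and that
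\[\sum_{\alpha\in\mc I_K^r}y_\alpha\otimes y_\alpha^* = \sum_k\nu_{Kr}(k)R_k, \qquad \text{whence} \qquad \sum_{\alpha\in\mc I_K^r}\|P_ky_\alpha\|_2^2 = \nu_{Kr}(k).\]
This verifies condition \eqref{speed} of Proposition \ref{prop:transfer}.

For condition \eqref{crossing}, first note that $|\tau_K(\pi)| \le 1$ for every pairing $\pi$. Indeed, give each block an independent label $k$ of law $\nu_K$ and its own matrix tensor factor $M_{d_k}(\C)$. Place $U^k$ at the first point of the block and $(U^k)^*$ at the second, both acting on that factor and on $L^\infty(\G)$. Then $\tau_K(\pi)$ is the expected normalized trace of the resulting product of unitaries.

Now let $\pi$ have a crossing. By repeated deletion, we may assume that it has no block of the form $\{i,i+1\}$. Choose a block $\{i<j\}$ with $j-i$ minimal. The $r = j-i-1 \ge 1$ points between $i$ and $j$ are all paired with points outside $[i,j]$. Put $\Psi = \frac12(\id + \Phi)$, so that $\sum_ay_ayy_a = \Psi^K(y)$. By traciality,
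\[\tau_K(\pi) = \sum_{\alpha\in\mc I_K^r}\tau\big(\Psi^K(y_\alpha)\,o_\alpha\big),\]
where $o_\alpha$ is the word to the right of $j$ times the word to the left of $i$, summed over the indices of the blocks which lie outside $[i,j]$. The quantity $\sum_\alpha\tau(o_\alpha^*o_\alpha)$ equals $\tau_K(\pi')$ for another pairing $\pi'$, so it is at most $1$. By Theorem \ref{thm:gap}, $\Psi$ has norm $\eta < 1$ on the orthogonal complement of $\C1$. The Cauchy--Schwarz inequality now gives
\[|\tau_K(\pi)|^2 \le \sum_\alpha\|\Psi^K(y_\alpha)\|_2^2 \le \sum_\alpha\big(\|P_0y_\alpha\|_2^2 + \eta^{2K}\|y_\alpha\|_2^2\big) = \nu_{Kr}(0) + \eta^{2K} \longrightarrow 0. \qedhere\]
\end{proof}

\begin{rem}
Beyond the facts in Example \ref{ex:quantum}, the hypothesis $\dim B \ge 8$ was used only to invoke Theorem \ref{thm:gap}.
\end{rem}

\section{Fourier and Schur Multipliers} \label{section:schur}

Let $\varphi$ be a bounded function on a discrete group $\Gamma$. Its \emph{Fourier multiplier} is $T_\varphi:\lambda(g) \mapsto \varphi(g)\lambda(g)$, and its \emph{Schur multiplier} is $M_\varphi:[X_{st}] \mapsto [\varphi(s^{-1}t)X_{st}]$. Recall that $M_\varphi$ is completely bounded on $\mc S^p(\ell^2\Gamma)$ if $M_\varphi\otimes\id$ is bounded on $\mc S^p(\ell^2\Gamma\otimes\ell^2)$.

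\begin{thm} \label{thm:transference}
Let $\Gamma$ be a discrete group containing $\F_2$. There is a subset $E \subset \Gamma$ such that $M_{1_E}$ is completely bounded on $\mc S^p(\ell^2\Gamma)$ for every $1<p<\infty$, while $T_{1_E}$ is unbounded on $L^p(L\Gamma)$ for every $p \ne 2$.
\end{thm}

\begin{rem}
Fix $1<p<\infty$ with $p \ne 2$. By \cite{NeRi}, Theorem \ref{thm:transference} and the Tits alternative, a finitely generated linear group has the same completely bounded Fourier and Schur $p$-multipliers if and only if it is amenable. Our argument does not decide the case of non-amenable groups without free subgroups.
\end{rem}

We use two standard results, both valid for $1<p<\infty$. The first is due to Pisier and Xu \cite{PiXu97}: if $(x_k)$ is a finite martingale difference sequence in a tracial von Neumann algebra and $|\epsilon_k| \le 1$, then $\|\sum\epsilon_kx_k\|_p \le \beta_p\|\sum x_k\|_p$, where $\beta_p$ depends only on $p$. The second is Bourgain's Marcinkiewicz theorem \cite{Bo}: a bounded function $\psi$ on $\Z$ with uniformly bounded variation on dyadic intervals is a bounded Fourier multiplier on $L^p(\T;\mc S^p)$. We write $m_p(\psi)$ for the norm of this multiplier.

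\begin{prop} \label{prop:schur}
Let $1<p<\infty$, let $\psi:\Z\to\C$, and put $\varphi(g) = \psi(|g|)$ for $g \in \F_r$. The completely bounded norm of $M_\varphi$ on $\mc S^p(\ell^2\F_r)$ is at most $(1+\beta_p)^2m_p(\psi)$.
\end{prop}

\begin{proof}
It suffices to consider matrices $X = [X_{st}]$ indexed by a finite subset of $\F_r$, with entries in a matrix algebra. Let $(s|t)$ be the length of the longest common prefix of $s$ and $t$, so that $|s^{-1}t| = |s| + |t| - 2(s|t)$. For $k \in \N$, the condition ``$s=t$ or $(s|t) \ge k$'' is an equivalence relation. Let $\mc E_k$ be the trace-preserving conditional expectation onto the corresponding block diagonal matrices. These algebras decrease with $k$. Moreover $\mc E_0 = \id$, and for large $k$ the map $\mc E_k$ is the expectation $\mc E_\infty$ onto the diagonal.

Put $V_\theta X = [e^{i\theta|s^{-1}t|}X_{st}]$, and let $u_\theta$ be the diagonal unitary with entries $e^{i\theta|s|}$. The map $\mc E_k - \mc E_{k+1}$ keeps exactly the entries with $s \ne t$ and $(s|t) = k$. Therefore
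\[V_\theta X = \mc E_\infty X + u_\theta\Big(\sum_{k \ge 0}e^{-2ik\theta}(\mc E_k - \mc E_{k+1})X\Big)u_\theta.\]
The sum is a martingale transform, so $\|V_\theta X\|_p \le (1+\beta_p)\|X\|_p$ for all $\theta$.

We finish with the transference argument of Coifman and Weiss \cite{CoWe}. The multiplier $\psi$ maps the function $\theta\mapsto V_\theta X$ to the function $\theta\mapsto V_\theta M_\varphi X$. Since $V_{-\theta}V_\theta = \id$,
\[\|M_\varphi X\|_p \le (1+\beta_p)\Big(\int_0^{2\pi}\|V_\theta M_\varphi X\|_p^p\,\frac{d\theta}{2\pi}\Big)^{1/p} \le (1+\beta_p)^2m_p(\psi)\|X\|_p. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transference}]
Fix a copy of $\F_3$ in $\Gamma$, and let $E \subset \F_3$ be the set of words whose length in $\F_3$ is a power of $2$. The indicator function of the powers of $2$ has uniformly bounded variation on dyadic intervals. By Proposition \ref{prop:schur}, $M_{1_E}$ is completely bounded on $\mc S^p(\ell^2\F_3)$. On $\Gamma$, the map $M_{1_E}$ first restricts a matrix to the diagonal blocks indexed by the left cosets of $\F_3$, and then acts on each block as it does on $\F_3$. So it is completely bounded on $\mc S^p(\ell^2\Gamma)$.

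For the Fourier multiplier we may assume that $2<p\le4$, by Remark \ref{rem:reduction}. Given $n$, let $N > 18n^2$ be a power of $2$. Take $x$ and $l$ from Theorem \ref{thm:core}, and form $\iota_k(x) \in L\F_3 \subset L\Gamma$ as in Section \ref{section:free}, with $k = N-l-n-1$. All lengths occurring in $\iota_k(x)$ are within $9n^2$ of $N$, so $N$ is the only power of $2$ among them. As in \eqref{eqn:shift}, $T_{1_E}\iota_k(x) = \iota_k(x^{[l]})$. Hence $\|T_{1_E}\|_{p\to p} \ge cn^{\frac12-\frac1p}$ for every $n$.
\end{proof}

\section{Appendix -- Proof of Lemma \ref{lem:packets}} \label{section:appendix}

\begin{proof}[Proof of Lemma \ref{lem:packets}]
The polynomial $D_M^3$ has at most $3M$ non-zero coefficients, and their sum is $M^3$. By the Cauchy--Schwarz inequality, $\|D_M^3\|_2^2 \ge M^5/3$. Since $|D_M(t)| \le \min\{M,\pi/|t|\}$ for $|t| \le \pi$, we obtain
\[|f_M(t)| \le CM^{1/2}(1+M|t|)^{-3} \qquad (|t| \le \pi).\]
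In particular,
\begin{align} \label{eqn:kernel}
\|f_M\|_\infty \le CM^{1/2}, \qquad \int_{-\pi}^\pi|f_M(t)|\,dt \le CM^{-1/2}, \qquad \int_{-\pi}^\pi|t|\,|f_M(t)|\,dt \le CM^{-3/2}.
\end{align}
By \eqref{eqn:radial},
\begin{align} \label{eqn:packet}
g_{M,\theta}(t)\sin t = \zeta(t)f_M(\theta+t) + \overline{\zeta(t)}f_M(\theta-t) \qquad (0 \le t \le \pi).
\end{align}

For \eqref{edge}, we combine \eqref{eqn:packet} with $d\mu \le 2\sin^2t\,dt$ and use periodicity:
\begin{align*}
\|g_{M,\theta}\|_1 &\le 2\int_{-\pi}^\pi|f_M(\theta+t)|\,|\sin t|\,dt = 2\int_{-\pi}^\pi|f_M(t)|\,|\sin(t-\theta)|\,dt \\
&\le 2\int_{-\pi}^\pi|f_M(t)|\,(|t|+|\theta|)\,dt \le CM^{-1/2}(M^{-1} + |\theta|).
\end{align*}

For \eqref{bulk} and \eqref{overlap}, it suffices by \eqref{eqn:kernel} to show that
\[|g_{M,\theta}(t)| \le C\big(|f_M(\theta+t)| + |f_M(\theta-t)| + M^{-1/2}\big) \qquad \big(\tfrac\pi4 \le \theta \le \tfrac{3\pi}4,\ 0 \le t \le \pi\big).\]
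If $\pi/8 \le t \le 7\pi/8$, this is immediate from \eqref{eqn:packet}. On the two remaining intervals, both $\theta+t$ and $\theta-t$ stay at distance at least $\pi/8$ from $2\pi\Z$. At such points $|D_M| \le 8$ and $|D_M'| \le M^2$, so that $|f_M| + |f_M'| \le CM^{-1/2}$. The function in \eqref{eqn:packet} therefore has derivative bounded by $CM^{-1/2}$ on these two intervals. It vanishes at $t=0$ and $t=\pi$, so it is bounded there by $CM^{-1/2}\sin t$. Dividing by $\sin t$ gives $|g_{M,\theta}(t)| \le CM^{-1/2}$, as required.
\end{proof}

\end{document}
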